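# Exponential sums over subgroups beyond the threshold $p^{C/\log\log p}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that multiplicative subgroups of $\mathbb F_p^*$ of order at least $p^{1/(\log\log p)^{1+c}}$ are equidistributed, where $c>0$ is absolute. The previous threshold was Bourgain's $p^{C/\log\log p}$. We also show that the dependence on $1/\varepsilon$ in the Bourgain–Glibichuk–Konyagin theorem, and in Waring's problem for subgroups of order $p^\varepsilon$, is subexponential.

## 1. Introduction

For a prime $p$ and a subgroup $\Gamma\le\mathbb F_p^*$, put
$$S(\Gamma)=\max_{a\ne0}\frac1{|\Gamma|}\Big|\sum_{\gamma\in\Gamma}e^{2\pi i a\gamma/p}\Big|.$$

### Previous results

Bourgain, Glibichuk and Konyagin [BGK] proved that $|\Gamma|\ge p^\varepsilon$ implies $S(\Gamma)\ll_\varepsilon p^{-\nu}$ for some $\nu=\nu(\varepsilon)>0$. Bourgain [B] obtained $\nu=\exp(-C/\varepsilon)$, and $S(\Gamma)=o(1)$ for $|\Gamma|\ge p^{C/\log\log p}$. Shkredov [S, Corollary 16] improved the constants, obtaining $\nu=\varepsilon2^{-7-2/\varepsilon}$. Kowalski [K] records this as the sharpest known result. Glibichuk and Konyagin [GK, Corollary 1.3] showed that such a subgroup is an additive basis of order $O(4^{1/\varepsilon})$.

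To my knowledge, all known bounds of these kinds depend at least exponentially on $1/\varepsilon$, and cancellation was open for general subgroups of order $p^{o(1/\log\log p)}$. We show that neither limitation is necessary.

### New results

**Theorem 1.** There are absolute constants $c,C>0$ such that, for every prime $p$, every $0<\varepsilon\le1$ and every subgroup $\Gamma\le \mathbb F_p^*$ with $|\Gamma|\ge p^\varepsilon$,
$$S(\Gamma)\le2p^{-\nu},\qquad \nu=\exp\big(-C\varepsilon^{-(1-c)}\big).$$

Here $\varepsilon$ may depend on $p$.

**Corollary 2.**

1. If $|\Gamma|\ge p^{1/(\log\log p)^{1+c}}$, then $S(\Gamma)\le\exp(-(\log p)^{1-o(1)})$.
2. If $|\Gamma|\ge p^\varepsilon$ and $p\ge p_0(\varepsilon)$, then $\Gamma$ is an additive basis of $\mathbb F_p$ of order $\exp(O(\varepsilon^{-(1-c)}))$.

*Proof.* In (1), $\nu=\exp(-C(\log\log p)^{1-c^2})=(\log p)^{-o(1)}$. In (2), $S(\Gamma)\le p^{-\nu/2}$ for large $p$. By Fourier inversion, every residue is a sum of $k$ elements of $\Gamma$ once $S(\Gamma)^k\le1/p$. ∎

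The method also gives the following result, in which $H$ is Shannon entropy.

**Theorem 3.** For every integer $g\ge2$ there is $c_g>0$ such that the following holds for all sufficiently large primes $p$. If $X$ takes values in $\mathbb F_p$, $gX$ has the same law as $X$, and $X'$ is an independent copy of $X$, then
$$H(X+X')-H(X)\ge c_g\min\{H(X),\ \log p-H(X)\}.$$
In particular, a nonempty set with $\{ga:a\in A\}=A$ satisfies $|A+A|\ge|A|\min\{|A|,p/|A|\}^{c_g}$.

The constant $c$ is effective but small. The conjecture of Montgomery, Vaughan and Wooley [MVW], which predicts cancellation whenever $|\Gamma|/\log p\to\infty$, remains open.

### Method

The starting point is the observation of Olmezov, Semchankau and Shkredov [OSS] that level sets of convolutions inherit *approximate* multiplicative invariance, and so can be fed back into sum-product arguments. We use a version in which approximate invariance passes to all sums and to all fibres of linear maps (Lemma 4).

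This lets us minimise entropic doubling over a class closed under those operations. The minimisation and the fibring inequality follow Gowers, Green, Manners and Tao [GMT, GGMT]. We show that a minimiser obeys a parallelogram law, as a Gaussian does. An entropy version of Dobrowolski's congruence argument [D] then shows that short additive relations in a dense subset of $\Gamma$ survive raising all terms to a prime power. This makes such relations rare, which forces large doubling.

Besides standard entropy and Plünnecke–Ruzsa inequalities, we use two results.

* **Incidences** (Lewko [L, Theorem 1]). Any $m$ points and $n$ lines in $\mathbb F_p^2$ have at most $3(mn)^{2/3}+m+n+mn/p$ incidences.
* **Balog–Szemerédi–Gowers** ([TV, Theorem 2.29], with Ruzsa's triangle inequality). Let $K\ge1$. Suppose at least $\alpha|\Lambda|^2$ pairs from $\Lambda\subseteq\mathbb F_p$ have their difference in a set of size at most $K|\Lambda|$. Then some $A\subseteq\Lambda$ has $|A|\gg\alpha|\Lambda|$ and $|A-A|\le(2K/\alpha)^{O(1)}|A|$.

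All implied constants are absolute. From now on $\Gamma$ is a subgroup containing $-1$, and
$$N=|\Gamma|,\qquad b=\frac{\log p}{\log N},\qquad \varphi(h)=\min\{h,\log p-h\}.$$

## 2. Mixtures and inherited invariance

A *mixture* on $\mathbb F_p^r$ is a Borel probability measure on the simplex of probability distributions on $\mathbb F_p^r$. For a random vector $X$ and a random variable $E$, we write $\mathbf X=(X\mid E)$ for the law of the conditional distribution of $X$ given $E$. Every mixture arises this way, and a single distribution counts as a mixture. Put $H(\mathbf X)=H(X\mid E)$ and $a\mathbf X=(aX\mid E)$.

Sums of mixtures always use independent copies: $\mathbf X+\mathbf Y=(X+Y\mid E,F)$, where $(X,E)$ and $(Y,F)$ are independent. This applies also to $\mathbf X+\mathbf X$.

Call $\mathbf X$ **$\kappa$-spread** if $(-1)\mathbf X=\mathbf X$ and, as a measure, $\mathbf X$ is at most $e^\kappa$ times some mixture invariant under dilation by $\Gamma$. The $\kappa$-spread mixtures form a weakly compact set, on which entropies of sums are continuous.

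**Lemma 4 (inheritance).** Let $(X_i,E_i)$, $1\le i\le n$, be independent, with $(X_i\mid E_i)$ being $\kappa_i$-spread. Put $X=(X_1,\dots,X_n)$. For any linear maps $\pi,\pi'$, the mixture $(\pi X\mid\pi'X,E_1,\dots,E_n)$ is $\sum\kappa_i$-spread.

*Proof.* For $Z\sim\mu_1\otimes\dots\otimes\mu_n$, let $K(\mu_1,\dots,\mu_n)$ be the mixture $(\pi Z\mid\pi'Z)$. The kernel $K$ commutes with simultaneous nonzero dilation. Integrate it against the product of the given mixtures, and against the product of their invariant majorants. ∎

Define $\langle\mathbf A|\mathbf B\rangle=H(\mathbf A+\mathbf B)-H(\mathbf B)\ge0$. The Kaimanovich–Vershik inequality states that
$$H(\mathbf A+\mathbf B+\mathbf C)+H(\mathbf C)\le H(\mathbf A+\mathbf C)+H(\mathbf B+\mathbf C).\tag{1}$$
We also have
$$\begin{aligned}
\langle\mathbf A|\mathbf C\rangle&\le\langle\mathbf A|\mathbf B\rangle+\langle\mathbf B|\mathbf C\rangle,\\
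\langle\mathbf A+\mathbf B|\mathbf C\rangle&\le\langle\mathbf A|\mathbf C\rangle+\langle\mathbf B|\mathbf C\rangle,\\
\langle(a+a')\mathbf A|\mathbf B+\mathbf B\rangle&\le\langle a\mathbf A|\mathbf B\rangle+\langle a'\mathbf A|\mathbf B\rangle.
\end{aligned}\tag{2}$$
The first two follow from (1). The third is data processing: for independent $X,Y,Y'$,
$$I(X:(a+a')X+Y+Y')\le I(X:aX+Y)+I(X:a'X+Y').$$

Let $\sigma:\mathbb F_p^r\to\mathbb F_p$ be the sum of the coordinates. For $\mathbf U=(U\mid E)$ on $\mathbb F_p^r$, put
$$\mathbf U^{(1)}=\sigma\mathbf U=(\sigma U\mid E),\qquad \mathbf U^{(j+1)}=(U_j\mid\sigma U,U_1,\dots,U_{j-1},E)\quad(1\le j<r).$$
Then $\sum_jH(\mathbf U^{(j)})=H(\mathbf U)$. For an independent $\mathbf V=(V\mid F)$ we have the *fibring inequality*
$$\langle\mathbf U|\mathbf V\rangle\ge\sum_{j=1}^r\langle\mathbf U^{(j)}|\mathbf V^{(j)}\rangle+I(U+V:\sigma U\mid\sigma U+\sigma V,E,F).\tag{3}$$
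Indeed, condition throughout on $E,F$. Then $H(U+V)$ equals $H(\sigma U+\sigma V)+H(U+V\mid\sigma U,\sigma V)$ plus the last term of (3). Expand the conditional entropy by the chain rule, and condition each term further on the earlier coordinates of both $U$ and $V$.

## 3. A sum-product lower bound

**Lemma 5.** Let $\mathbf X$ be a mixture on $\mathbb F_p$.

(a) If $\mathbf X$ is $\kappa$-spread, then $\langle\mathbf X|\mathbf X\rangle+1\gg\min\{\log N-\kappa,\ \varphi(H(\mathbf X))\}$.

(b) If $\langle a\mathbf X|\mathbf X\rangle\le t$ for all $a$ in a nonempty set $B\subseteq\mathbb F_p^*$, then $t+1\gg\min\{\log|B|,\ \varphi(H(\mathbf X))\}$.

*Proof.* For distributions, put $D(\mu,\mu')=H(\mu*\mu')-\frac12H(\mu)-\frac12H(\mu')$. This is at least $\frac12|H(\mu)-H(\mu')|$. We first prove that
$$D(a\mu,\mu')\le t\ \text{ for all }a\in B\quad\Longrightarrow\quad t+1\gg\min\{\log|B|,\varphi(H(\mu'))\}.\tag{4}$$

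Let $U\sim\mu$ and $V\sim\mu'$ be independent, and put $W=aU+V$, $h=H(V)$ and $\tau=t+2$. For a variable $Z$ with mass function $p_Z$, write $i_Z=-\log p_Z(Z)$.

Direct summation gives $\mathbb Ee^{i_V-i_W}\le1$. Hence $\mathbb E|i_W-i_V|\le H(W)-H(V)+2$, and likewise with $U$ in place of $V$. These two bounds sum to at most $2\tau$. By independence and Jensen's inequality,
$$\mathbb E|i_U-h|\le\mathbb E|i_U-i_V|\le2\tau.$$
Therefore $\mathbb E|i_V-h|$ and $\mathbb E|i_W-h|$ are at most $4\tau$.

Put $K=e^{20\tau}$. Let $S_U,S_V,S_a$ be the sets on which $p_U,p_V,p_W$ respectively lie in $[e^{-h}/K,Ke^{-h}]$. Each has size at most $Ke^h$. By Markov's inequality, $(U,V,W)\in S_U\times S_V\times S_a$ with probability at least $1/2$. So the points $S_U\times S_V$ and the lines $au+v=w$, for $a\in B$ and $w\in S_a$, have at least $|B|e^{2h}/(2K^2)$ incidences. The incidence theorem gives
$$\frac1{2K^2}\le3K^2|B|^{-1/3}+K^2|B|^{-1}+Ke^{-h}+K^3e^h/p,$$
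which proves (4).

For (a), put $t=\langle\mathbf X|\mathbf X\rangle$ and choose $\mu'$ with $\mathbb E_{\mu\sim\mathbf X}D(\mu,\mu')\le t$. Then $|H(\mu')-H(\mathbf X)|\le2t$. The set $\{\mu:D(\mu,\mu')\le2t\}$ has mass at least $1/2$ under $\mathbf X$, hence at least $e^{-\kappa}/2$ under an invariant mixture. So for some $\mu$ it contains $\gamma\mu$ for at least $e^{-\kappa}N/2$ elements $\gamma\in\Gamma$. Apply (4).

For (b), choose $\mu'$ with $\mathbb E_{a\in B}\mathbb E_{\mu\sim\mathbf X}D(a\mu,\mu')\le t$. Again $|H(\mu')-H(\mathbf X)|\le2t$. For some $\mu$, at least half of the $a\in B$ satisfy $D(a\mu,\mu')\le2t$. Apply (4). ∎

## 4. Stable pairs

For a pair $P=(\mathbf A,\mathbf B)$ of mixtures, define
$$u_1=\langle\mathbf A|\mathbf A\rangle,\qquad u_2=u_1+\langle\mathbf A|\mathbf B\rangle,\qquad u_3=u_1+\langle\mathbf B|\mathbf A\rangle,\qquad G(P)=(u_1u_2u_3)^{1/3}.$$
Note that $G\ge u_1$ and $u_2-u_3=H(\mathbf A)-H(\mathbf B)$.

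Let $Q$ exceed a sufficiently large absolute constant, put $\delta=Q^{-8}$, and let $\kappa=0$ or $\kappa\ge1$. Let $P_*=(\mathbf X,\mathbf Y)$ be a pair of $\kappa$-spread mixtures on $\mathbb F_p$ with
$$d:=\langle\mathbf X|\mathbf X\rangle>0.$$
Call a pair $(\mathbf A,\mathbf B)$ on $\mathbb F_p$ *allowed* if both entries are $Q^2\kappa$-spread and $|H(\mathbf A)-H(\mathbf X)|\le Q^3d$. Call $P_*$ **stable** if
$$G(P_*)\le G(\mathbf X,\mathbf X)\qquad\text{and}\qquad G(P)\ge(1-\delta)G(P_*)\ \text{ for every allowed }P.$$

In Sections 4 and 5 we fix a stable pair. The first condition gives $d\le u_i(P_*)\le4d$ for each $i$. Define the *excess* of a pair on $\mathbb F_p$ by
$$\operatorname{ex}(P)=\frac13\sum_{i=1}^3\frac{u_i(P)}{u_i(P_*)}-1.$$
It is unchanged by simultaneous nonzero dilation of the two entries. It is an affine function of the second entry, regarded as a measure.

**Lemma 6.** An allowed pair $P=(\mathbf A,\mathbf B)$ has $\operatorname{ex}(P)\ge-\delta$. If also $\operatorname{ex}(P)\le\eta$, where $\delta\le\eta\le1$, then
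$$\langle\mathbf A|\mathbf A\rangle=d+O(\sqrt\eta\,d),\qquad H(\mathbf A)-H(\mathbf B)=H(\mathbf X)-H(\mathbf Y)+O(\sqrt\eta\,d).$$

*Proof.* Put $t_i=u_i(P)/u_i(P_*)$. Their geometric mean is at least $1-\delta$, which gives the first claim. Next,
$$t_1+t_2+t_3-(\sqrt{t_1}-\sqrt{t_2})^2=2\sqrt{t_1t_2}+t_3\ge3(1-\delta),$$
and the same holds after permuting indices. Since $3(1-\delta)\le t_1+t_2+t_3\le3(1+\eta)$, each $t_i$ is $1+O(\sqrt\eta)$. ∎

In particular, *two allowed pairs with small excess and the same second entry have first entries of nearly equal entropy.* The next lemma supplies such pairs, even from slightly dependent summands.

**Lemma 7.** Let $r\in\{2,3\}$. Let $\mathbf U=(U\mid E)$ be a mixture on $\mathbb F_p^r$ with marginals $\mathbf U_i=(U_i\mid E)$. Let $\mathbf V$ be the independent product of mixtures $\mathbf V_1,\dots,\mathbf V_r$. Suppose that

* $\mathbf U$ and $\mathbf V$ are $Q^2\kappa$-spread;
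* $s:=\sum_iH(\mathbf U_i)-H(\mathbf U)\le d$;
* $|H(\mathbf U_i)-H(\mathbf X)|\le100Q^2d$ for all $i$, and $H(\sigma\mathbf U)\le H(\mathbf X)+100Q^2d$.

Then $(\sigma\mathbf U,\sum_i\mathbf V_i)$ is allowed, and its excess is at most $\sum_i\operatorname{ex}(\mathbf U_i,\mathbf V_i)+2s/d+2\delta$.

*Proof.* Subadditivity of entropy gives $u_j(\mathbf U,\mathbf V)\le\sum_iu_j(\mathbf U_i,\mathbf V_i)+2s$ for $j=1,2,3$. By (3),
$$\sum_j\operatorname{ex}(\mathbf U^{(j)},\mathbf V^{(j)})\le\sum_i\operatorname{ex}(\mathbf U_i,\mathbf V_i)+2s/d.$$
Each $H(\mathbf U^{(j)})$ is at most $H(\mathbf X)+100Q^2d$, and their sum is at least $r(H(\mathbf X)-100Q^2d)-d$. So each is within $501Q^2d$ of $H(\mathbf X)$. By Lemma 4, all the pairs $(\mathbf U^{(j)},\mathbf V^{(j)})$ are allowed. Those with $j\ge2$ therefore have excess at least $-\delta$. ∎

In each application below, the first hypothesis follows from Lemma 4. The next statement is an analogue of the Kac–Bernstein property of Gaussians.

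**Lemma 8.** Let $(X_i,E_i)$, $1\le i\le4$, be independent realisations of $\mathbf X$. Put $E=(E_1,\dots,E_4)$ and $S=X_1+X_2+X_3+X_4$. Then
$$I(X_2-X_3:S\mid E)=O(\sqrt\delta\,d).$$

*Proof.* Given a pair $P$, replace each entry by the product of two independent copies of itself, obtaining $(\mathbf U,\mathbf V)$. Put $P^+=(\mathbf U^{(1)},\mathbf V^{(1)})$ and $P^-=(\mathbf U^{(2)},\mathbf V^{(2)})$. Passing from $P$ to $P^\pm$ changes the entropy of the first entry by $\pm u_1(P)$. By (3),
$$\operatorname{ex}(P^+)+\operatorname{ex}(P^-)\le2\operatorname{ex}(P).$$

For $P=P_*$, retain the information term of (3) in $u_1$. This gives
$$\operatorname{ex}(P_*^+)+\operatorname{ex}(P_*^-)+\frac1{3d}I(X_1+X_2:X_1+X_3\mid S,E)\le0.$$
Both pairs are allowed. Hence $\operatorname{ex}(P_*^+)\le\delta$ and
$$I(X_1+X_2:X_1+X_3\mid S,E)\le6\delta d.\tag{5}$$

By Lemma 6, $u_1(P_*^+)=d+O(\sqrt\delta d)$, so both pairs $(P_*^+)^\pm$ are allowed. Thus $(\mathbf A,\mathbf B):=(P_*^+)^-$ has excess at most $3\delta$. Its first entry is $\mathbf A=(X_1+X_2\mid S,E)$. Lemma 6 gives
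$$H(\mathbf A+\mathbf A)=H(\mathbf X+\mathbf X)-u_1(P_*^+)+\langle\mathbf A|\mathbf A\rangle=H(\mathbf X+\mathbf X)+O(\sqrt\delta d).$$

Now apply Lemma 7 twice, with $\mathbf V_1=\mathbf V_2=\mathbf B$. First take $\mathbf U$ to be the product of two copies of $\mathbf A$. Then take
$$\mathbf U=(X_1+X_2,\ -X_1-X_3\mid S,E).$$
Both marginals of the latter equal $\mathbf A$, and $s\le6\delta d$ by (5). All the entropies in the third hypothesis are $H(\mathbf X)+O(d)$.

The two resulting pairs have excess $O(\delta)$ and the same second entry $\mathbf B+\mathbf B$. By Lemma 6,
$$H(X_2-X_3\mid S,E)=H(\mathbf A+\mathbf A)+O(\sqrt\delta d).$$
Since $H(X_2-X_3\mid E)=H(\mathbf X+\mathbf X)$, the lemma follows. ∎

We write multisets additively, so that $n\mathbf a$ is $n$ copies of $\mathbf a$, and we ignore zero elements. For a multiset $\mathbf a$ in $\mathbb F_p$, put
$$\mathbf a\cdot\mathbf X=\sum_{a\in\mathbf a}a\mathbf X,\qquad\Psi(\mathbf a)=H(\mathbf a\cdot\mathbf X),\qquad\|a\|=\langle a\mathbf X|\mathbf X\rangle.$$
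The function $\Psi$ is monotone under inclusion and invariant under nonzero dilation.

Call $\mathbf a$ *admissible* if it has between $1$ and $Q$ elements, each with $\|a\|\le50Qd$. By (2), an admissible multiset satisfies
$$H(\mathbf X)\le\Psi(\mathbf a)\le H(\mathbf X)+50Q^2d.$$

**Proposition 9.** There is a set $T\subseteq\Gamma$ with $1\in T=-T$, $|T|\ge e^{-Q\kappa}N$ and $\|\gamma\|\le48d$ for all $\gamma\in T$, such that the following hold whenever the multisets shown are admissible:

(a) $\Psi(2\mathbf a)=\Psi(\mathbf a)+d+O(d/Q^2)$;

(b) $\Psi(\mathbf r+\{\gamma a\})=\Psi(\mathbf r+\{a\})+O(d/Q^2)$ for $\gamma\in T$;

(c) $\Psi(\mathbf r+4\{a\}+2\{a'\})=\Psi(\mathbf r+2\{a\}+\{a+a'\}+\{a-a'\})+O(d/Q^2)$.

*Proof.* Adding one term at a time, Lemma 7 shows that for admissible $\mathbf a$,
$$(\mathbf a\cdot\mathbf X,\ \mathbf a\cdot\mathbf Y)\text{ is allowed and has excess at most }2Q\delta.\tag{6}$$
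Part (a) follows from Lemma 6.

For (c), we may assume $a,a'\ne0$. Call the two multisets $\mathbf a$ and $\mathbf a'$, in the order shown. Use the notation of Lemma 8, and let $R$ be an independent realisation of $\mathbf r\cdot\mathbf X$. Let $\mathbf U$ be the mixture of
$$(R,\ aS,\ a'(X_2-X_3))$$
given all the conditioning variables, omitting $R$ if $\mathbf r$ is empty. Since
$$aS+a'(X_2-X_3)=aX_1+(a+a')X_2+(a-a')X_3+aX_4,$$
we have $\sigma\mathbf U=\mathbf a'\cdot\mathbf X$. Lemma 8 gives $s=O(\sqrt\delta d)$.

Take the $\mathbf V_i$ to be $\mathbf r\cdot\mathbf Y$, $(4\{a\})\cdot\mathbf Y$ and $(2\{a'\})\cdot\mathbf Y$. By (6) and Lemma 7, the pair $(\mathbf a'\cdot\mathbf X,\mathbf a\cdot\mathbf Y)$ is allowed and has excess $O(\sqrt\delta)$. Comparing it with (6), Lemma 6 gives $|\Psi(\mathbf a)-\Psi(\mathbf a')|=O(\delta^{1/4}d)$. This is (c).

It remains to construct $T$. If $\kappa=0$, then $\mathbf X$ is $\Gamma$-invariant and we take $T=\Gamma$. Suppose $\kappa\ge1$, and consider the set of distributions
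$$\Omega=\{\mu:\operatorname{ex}(\mathbf X,\mu)\le\delta\}.$$
It is invariant under negation. The function $\operatorname{ex}(\mathbf X,\mu)$ is at least $-1$ and has mean zero for $\mu\sim\mathbf Y$. So $\Omega$ has $\mathbf Y$-mass at least $\delta/2$.

Let $\mathbf M$ be an invariant mixture witnessing that $\mathbf Y$ is $\kappa$-spread. Then $\mathbf M(\Omega)\ge\rho:=\delta e^{-\kappa}/2$. By invariance and Cauchy–Schwarz, $\mathbb E_{\gamma\in\Gamma}\mathbf M(\Omega\cap\gamma^{-1}\Omega)\ge\rho^2$. Put
$$T=\{\gamma\in\Gamma:\mathbf M(\Omega\cap\gamma^{-1}\Omega)\ge\rho^2/2\}.$$
Then $1\in T=-T$ and $|T|/N\ge\rho^2/2\ge e^{-Q\kappa}$.

For $\gamma\in T$, let $\mathbf Z$ be $\mathbf M$ conditioned on $\Omega\cap\gamma^{-1}\Omega$. Both $\mathbf Z$ and $\gamma\mathbf Z$ are $Q\kappa$-spread and supported on $\Omega$. Hence $(\mathbf X,\mathbf Z)$ and $(\mathbf X,\gamma\mathbf Z)$ have excess at most $\delta$. In particular all their $u_i$ are at most $24d$, and (2) gives
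$$\|\gamma\|\le\langle\gamma\mathbf X|\gamma\mathbf Z\rangle+\langle\gamma\mathbf Z|\mathbf X\rangle\le48d.$$

Part (b) is trivial if $a=0$ or $\mathbf r$ is empty. Otherwise, (6) and Lemma 7 show that the pairs
$$(\mathbf r\cdot\mathbf X+\gamma a\mathbf X,\ \mathbf r\cdot\mathbf Y+\gamma a\mathbf Z),\qquad(\mathbf r\cdot\mathbf X+a\mathbf X,\ \mathbf r\cdot\mathbf Y+\gamma a\mathbf Z)$$
are allowed and have excess $O(Q\delta)$. Their second entries agree, so Lemma 6 gives (b). ∎

## 5. Short relations survive taking prime powers

**Proposition 10.** There is an absolute constant $C_0$ with the following property. Let $m\ge2$, let $\ell$ be a prime with $8m^2<\ell<p$, and take $Q=\ell^{C_0}$. Then for $\gamma_1,\dots,\gamma_m\in T$,
$$\gamma_1+\dots+\gamma_m=0\quad\Longrightarrow\quad\gamma_1^\ell+\dots+\gamma_m^\ell=0.$$
Moreover, every sum $a$ of at most $m$ elements of $T$ has $\|a\|=O(d\log m)$.

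*Proof.* A *formula of size $s$* is an expression with $s$ leaves from $T$, joined by binary operations $+$ and $\times$. By (2),
$$\|aa'\|\le\|a\|+\|a'\|,\qquad\|a+a'\|\le\|a\|+\|a'\|+2d.$$
Thus the value $a$ of a formula of size $s$ has $\|a\|\le50sd$.

Write $\mathbf a\to\mathbf a'$ for a sequence of steps of the following kinds, each applied to part of a multiset:

1. insert an element;
2. replace $\{\gamma a\}$ by $\{a\}$, where $\gamma\in T$;
3. replace $4\{a\}+2\{a'\}$ by $2\{a\}+\{a+a'\}+\{a-a'\}$, or conversely.

By Proposition 9, a step between admissible multisets decreases $\Psi$ by at most $O(d/Q^2)$. We first derive three rules, in which $z\in\mathbb F_p$ is arbitrary. We check admissibility afterwards.

**Splitting.** Inserting $a,a,a-a'$ and applying step 3 backwards gives
$$\{a+a'\}\to4\{a\}+2\{a'\}.\tag{7}$$
Suppose $a$ is a sum of $n$ terms, each a product of at most $\ell$ elements of $T$. Halve the sum repeatedly with (7), then use step 2. Since $6^{\lceil\log_2n\rceil}\le6n^3$, we obtain
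$$\{za\}\to6n^3\{z\}.\tag{8}$$

**Carrying.** Let $\mathbf c=\sum_{j=1}^{\ell-1}6\{jz\}$. We claim that
$$\mathbf c+\ell^2\{z\}\to\mathbf c+\{\ell z\}.$$
In rounds $n=1,\dots,\ell-1$, apply step 3 forwards with $(a,a')=(jz,z)$ for $j=1,\dots,n$. By induction, after $i$ moves of round $n$ the total change is
$$\{nz\}+\{(i+1)z\}-\{iz\}-(n^2+2i+1)\{z\}.$$
Before each move, therefore, at least six copies of $z$ and at least five copies of each $jz$ with $2\le j<\ell$ remain. So every move is possible. The final change is $\{\ell z\}-\ell^2\{z\}$, as claimed.

Put $M=36\ell^4$. By (8), $\mathbf c\to M\{z\}$. Insert $\mathbf c$, apply the claim $M$ times, and then convert $\mathbf c$. This gives
$$\ell^2M\{z\}\to M\{z\}+M\{\ell z\}.$$
Define $\mathbf D_t(z)=\sum_{j=0}^tM\{\ell^jz\}$. Insert $M\{z\}$ into $(\ell^2-1)\mathbf D_t(z)$ and apply the last rule to $z,\ell z,\dots,\ell^tz$ in turn. We obtain
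$$(\ell^2-1)\mathbf D_t(z)\to\mathbf D_{t+1}(z).\tag{9}$$

**Formulas.** If $a$ is the value of a formula of size $s$, then
$$\mathbf D_t(za)\to\mathbf D_{t+2s-2}(z).\tag{10}$$
We use induction on $s$. For $s=1$, use step 2. For a product, remove the two factors in succession and insert any missing elements. For a sum $a=a_1+a_2$, use (7), (9), the induction hypothesis, and (9) again:
$$\begin{aligned}\mathbf D_t(za)&\to4\mathbf D_t(za_1)+2\mathbf D_t(za_2)\to\mathbf D_{t+1}(za_1)+\mathbf D_{t+1}(za_2)\\&\to2\mathbf D_{t+2s-3}(z)\to\mathbf D_{t+2s-2}(z).\end{aligned}$$
Each node of the formula is processed once. The number of steps is therefore polynomial in $\ell$, $s$ and $t$.

**The congruence.** Suppose $\sum\gamma_i=0$ but $\xi:=\sum\gamma_i^\ell\ne0$. Telescoping the binomial theorem gives $\xi=\ell w$, where
$$w=-\sum_{j=2}^m\sum_{i=1}^{\ell-1}\frac1\ell\binom\ell i(\gamma_1+\dots+\gamma_{j-1})^i\gamma_j^{\ell-i}.$$
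The coefficients are integers below $2^\ell$, so their binary expansions give formulas of size $O(\ell)$. Thus $w$ has a formula of size $s=\ell^{O(1)}$. Put $t=2s$. By (10) and (8),
$$\mathbf D_0(\xi)\to\mathbf D_t(\ell),\qquad\mathbf D_0(\xi)\to6m^3\mathbf D_0(1).\tag{11}$$
Since $\mathbf D_{t+1}(1)=\mathbf D_t(\ell)+\mathbf D_0(1)$, inequality (1) gives
$$\Psi(\mathbf D_{t+1}(1))+\Psi(\mathbf D_0(\xi))\le\Psi(\mathbf D_t(\ell)+\mathbf D_0(\xi))+\Psi(\mathbf D_0(1)+\mathbf D_0(\xi)).\tag{12}$$

We apply (9) on the left of (12) and (11) on the right. These derivations use $\ell^{O(1)}$ steps and multisets of size $\ell^{O(1)}$.

Every element that occurs has a formula of size $\ell^{O(1)}$. Indeed, in the second derivation of (11), it is a signed sum of at most $m$ monomials of degree at most $\ell$. In the other derivations, it is a product of an integer of absolute value at most $\ell$, a power $\ell^j$ with $j\le t+1$, and at most $s$ subformulas of $w$ or differences of two subformulas.

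For large absolute $C_0$, all the multisets are therefore admissible and there are at most $Q$ steps. Using dilation invariance, (12) becomes
$$\Psi((\ell^2-1)\mathbf D_t(1))+\Psi(\mathbf D_0(1))\le\Psi(2\mathbf D_t(1))+\Psi(7m^3\mathbf D_0(1))+O(d/Q).$$
Proposition 9(a) and monotonicity now give
$$\lfloor\log_2(\ell^2-1)\rfloor\le1+\lceil\log_2(7m^3)\rceil+O(1/Q).$$
The error is less than $1$ and the other terms are integers. Hence $\ell^2-1<56m^3$, contradicting $\ell>8m^2$.

Finally, let $a$ be a sum of at most $m$ elements of $T$. By (8) and Proposition 9(a),
$$\|a\|=\Psi(\{a,1\})-\Psi(\{1\})\le\Psi(7m^3\{1\})-\Psi(\{1\})+d=O(d\log m).\qquad∎$$

Write $kT$ for the $k$-fold sumset of $T$.

**Lemma 11.** Let $T=-T\subseteq\Gamma$ with $|T|\ge\rho N$, and let $\ell\ne p$ be an odd prime. Suppose every vanishing sum of $2k$ elements of $T$ still vanishes when its terms are raised to the $\ell$th power. Then
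$$|kT|\ge\big\lfloor\rho^kN/(k\ell^k)\big\rfloor^k.$$

*Proof.* Put $z_0=1$. By averaging over $z_1,\dots,z_{k-1}\in\Gamma$, we can arrange that
$$W=\{\gamma\in\Gamma:z_j\gamma^{\ell^j}\in T\text{ for }0\le j<k\}$$
has at least $\rho^kN$ elements. Put $f_j(x)=\sum_{i=1}^kx_i^{\ell^j}$ and $f=(f_0,\dots,f_{k-1})$.

For $x,x'\in W^k$, an equality $f_j(x)=f_j(x')$ becomes a relation in $T$ after multiplication by $z_j$. It therefore implies $f_{j+1}(x)=f_{j+1}(x')$. So $f_0$ determines $f$ on $W^k$, and $|f(W^k)|\le|kT|$.

The Jacobian $\det(\ell^jx_i^{\ell^j-1})$ is a nonzero polynomial, so the $f_j$ are algebraically independent over $\mathbb F_p$. (By the chain rule, a relation of least degree would have all partial derivatives zero, and so would be a $p$th power.)

Let $n=\lfloor|W|/(k\ell^k)\rfloor$. If $|f(W^k)|<n^k$, then some nonzero polynomial $R$ of degree less than $n$ in each variable vanishes on $f(W^k)$. Then $R\circ f$ is a nonzero polynomial of degree less than $|W|$ that vanishes on $W^k$. This is impossible. ∎

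## 6. Growth of spread mixtures

### Finding a stable pair

Let $\mathbf X_0$ be $\kappa_0$-spread, where $\kappa_0=0$ or $\kappa_0\ge1$. Put $h_0=H(\mathbf X_0)$ and $d_0=\langle\mathbf X_0|\mathbf X_0\rangle$, and suppose that
$$\varphi(h_0)>0,\qquad d_0\le\tfrac14Q^{-11}\varphi(h_0).\tag{13}$$

Set $r_0=0$. Let $\mathcal C_i$ be the compact set of pairs $(\mathbf A,\mathbf B)$ of $Q^{2i}\kappa_0$-spread mixtures with $|H(\mathbf A)-h_0|\le r_i$. Put
$$F_i=\min_{\mathcal C_i}G,\qquad r_{i+1}=r_i+Q^3F_i.$$
Then $F_0\le G(\mathbf X_0,\mathbf X_0)\le2d_0$. Let $j\le\infty$ be the first index with $F_{j+1}\ge(1-\delta)F_j$. For finite $i\le j$,
$$F_i\le2d_0(1-\delta)^i,\qquad r_i\le2Q^{11}d_0\le\varphi(h_0)/2.\tag{14}$$

Every mixture with $0<H(\mathbf A)<\log p$ has $\langle\mathbf A|\mathbf A\rangle>0$. Otherwise $H(\mu*\mu')=H(\mu)=H(\mu')=H(\mathbf A)$ for almost all pairs $\mu,\mu'\sim\mathbf A$. Since $\mu$ is not a point mass, strict concavity of entropy makes $\mu'$ invariant under a nonzero translation. Then $\mu'$ is uniform, a contradiction.

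By compactness and (14), $j$ is therefore finite. Let $(\mathbf X,\mathbf Y)$ minimise $G$ on $\mathcal C_j$, and put $\kappa=Q^{2j}\kappa_0$. Then $(\mathbf X,\mathbf X)\in\mathcal C_j$, and every allowed pair lies in $\mathcal C_{j+1}$ because $d\le F_j$. So $(\mathbf X,\mathbf Y)$ is stable, and
$$d\le2d_0,\qquad\varphi(H(\mathbf X))\ge\varphi(h_0)/2.\tag{15}$$

### Proof of Theorem 3

We may assume $\varphi(H(X))>0$. Put $m=g+1$, choose a prime $\ell>8m^2$, and let $Q=\ell^{C_0}$ and $p>g^\ell$. Let $\Gamma$ be generated by $g$ and $-1$.

Let $\mathbf X_0$ give mass $1/2$ to each of the laws of $X$ and $-X$. It is $0$-spread. The entropic Ruzsa triangle inequality gives $d_0\le2(H(X+X')-H(X))$.

If (13) held, we would obtain a stable pair with $\kappa=0$ and $T=\Gamma$. Applying Proposition 10 to the relation $g-1-\dots-1=0$ would give $p\mid g^\ell-g$, which is impossible. So (13) fails, and we can take $c_g=Q^{-11}/8$. The statement for sets follows by taking $X$ uniform on $A$. ∎

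### General subgroups

**Theorem 12.** There are absolute constants $0<c_1\le1/3$ and $C_1\ge1$ with the following property. Let $\mathbf X_0$ be $\kappa_0$-spread, where
$$1\le\kappa_0\le e^{-C_1b^{2/3}}\log N,$$
and suppose $\varphi(H(\mathbf X_0))\ge\frac14\log N$. Then
$$\langle\mathbf X_0|\mathbf X_0\rangle\ge C_1^{-1}b^{-1+c_1}\varphi(H(\mathbf X_0)).$$

*Proof.* Put $c_1=1/(96C_0)$ and $k=\lceil2b^{2c_1}\rceil$. Choose a prime $\ell\in(32k^2,64k^2)$ and put $Q=\ell^{C_0}$. Then $Q^{12}\ll b^{1/2}$. If (13) fails we are done, so assume it and use the construction above.

Put $J=\lceil C_2Q^8\log(2b)\rceil$, where $C_2$ is a large absolute constant. Then $Q^{2J+2}=\exp(O(b^{2/3}))$. If $C_1$ is large enough in terms of $C_0$ and $C_2$, the hypothesis makes $N$ large and gives
$$Q^{2J+2}\kappa_0\le\tfrac14\log N,\qquad k\ell^k\le N^{1/8}.\tag{16}$$
In particular $\ell<p$.

For $i\le\min\{j,J\}$, Lemma 5(a), (14) and (16) show that $u_1\gg\log N$ throughout $\mathcal C_i$. On the other hand, $F_i\le2b(1-\delta)^i\log N$. For large $C_2$ this forces $j<J$. Thus our stable pair has
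$$d\gg\log N,\qquad kQ\kappa\le Q^2\kappa\le\tfrac14\log N.$$

Apply Proposition 10 with $m=2k$, and then Lemma 11 with $\rho=e^{-Q\kappa}$. By (16),
$$|kT\setminus\{0\}|\ge\lfloor N^{5/8}\rfloor^k-1\ge N^{k/2}.$$
Proposition 10 also gives $\|a\|=O(d\log k)$ for every $a\in kT$. By Lemma 5(b) and (15),
$$d_0\log k\gg\min\{k\log N,\varphi(h_0)\}\ge\min\{k/b,1\}\,\varphi(h_0).$$
Since $\min\{k/b,1\}/\log k\gg b^{-1+c_1}$, the theorem follows. ∎

## 7. Proof of Theorem 1

We pass from a large exponential sum to a spread mixture with small doubling. The use of level sets of the Fourier transform is standard in this subject; compare [BGK] and [TV, Chapter 4].

Call the given subgroup $\Gamma_0$, and put $\Gamma=\Gamma_0\cup(-\Gamma_0)$. Then $b\le1/\varepsilon$. Define
$$f(a)=\mathbb E_{\gamma\in\Gamma_0}e^{2\pi ia\gamma/p},\qquad\theta_0=S(\Gamma_0)>0.$$
The function $|f|$ is $\Gamma$-invariant. Put $c=c_1/2$. It suffices to prove, for some absolute $C_3$, that
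$$\log(2/\theta_0)\ge\exp(-C_3b^{1-c})\log N,\tag{17}$$
because $\log N=b^{-1}\log p$ and the factor $b^{-1}$ can be absorbed into the exponential.

Let $\lambda=C_1^{-1}b^{-1+c_1}$, and let $\beta>0$ be a small absolute constant. Put
$$n=\Big\lceil\frac{5\log(2b)}{\beta\lambda}\Big\rceil,\qquad\theta_{i+1}=\theta_i^2/2,\qquad t=\log(2/\theta_n)=2^n\log(2/\theta_0).$$
Then $n=O(b^{1-c})$ and $t\ge1$. Suppose (17) fails. By taking $C_3$ large, we can ensure that
$$t\le e^{-C_4b^{2/3}}\log N\tag{18}$$
for any prescribed absolute constant $C_4$. We take $C_4$ large in terms of $C_1$ and $\beta$.

**A slowly growing level set.** Put $\Lambda_i=\{a:|f(a)|\ge\theta_i\}$ and $h_i=\log|\Lambda_i|$. These sets are nested and $\Gamma$-invariant, and each contains a coset of $\Gamma$. Parseval's identity and (18) give
$$N\le|\Lambda_i|\le\frac{2p}{N\theta_i^2}\le\frac p{\sqrt N}\qquad(0\le i\le n).$$
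Thus $h_i/(\log p-h_i)$ lies in $[1/(2b),2b]$.

If $h_{i+1}-h_i>\beta\lambda\varphi(h_i)$, this ratio increases by a factor of at least $1+\beta\lambda$. That cannot happen $n$ times. So for some $i<n$,
$$\log K\le\beta\lambda\varphi(h_i),\qquad\text{where }K=|\Lambda_{i+1}|/|\Lambda_i|.$$

Write $\Lambda=\Lambda_i$ and $\alpha=\theta_{i+1}\ge e^{-t}$. Choose unimodular $\omega_a$ with $\omega_af(a)=|f(a)|$. By Cauchy–Schwarz,
$$\theta_i^2|\Lambda|^2\le\mathbb E_{\gamma\in\Gamma_0}\Big|\sum_{a\in\Lambda}\omega_ae^{2\pi ia\gamma/p}\Big|^2\le\sum_{a,a'\in\Lambda}|f(a-a')|.$$
Hence at least $\alpha|\Lambda|^2$ pairs have their difference in $\Lambda_{i+1}$. The Balog–Szemerédi–Gowers theorem gives $A\subseteq\Lambda$ with
$$\rho:=|A|/|\Lambda|\gg\alpha,\qquad|A-A|\le(2K/\alpha)^{O(1)}|A|.$$

**A spread mixture.** Every dilate $\gamma A$ with $\gamma\in\Gamma$ lies in $\Lambda$. By Cauchy–Schwarz, $\mathbb E_{\gamma\in\Gamma}|A\cap\gamma A|\ge\rho|A|$. So the set
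$$B=\{\gamma\in\Gamma:|A\cap\gamma A|\ge\rho|A|/2\}$$
has at least $\rho N/2$ elements. For $\gamma,\gamma'\in B$, Ruzsa's triangle inequalities for differences and sums give
$$|A-\gamma A|\le\frac{|A-A|^2}{|A\cap\gamma A|},\qquad|\gamma A\pm\gamma'A|\le\frac{|A-\gamma A|\,|A-\gamma'A|}{|A|}\le(2K/\alpha)^{O(1)}|A|.$$

Let $\mathbf X_0$ be the law of the uniform distribution on $\gamma A$, where $\gamma$ is uniform in $B\cup(-B)$. Comparing with $\gamma$ uniform in $\Gamma$ shows that $\mathbf X_0$ is $O(t)$-spread. Moreover,
$$H(\mathbf X_0)=h_i-O(t),\qquad\langle\mathbf X_0|\mathbf X_0\rangle\ll\log K+t.$$

By (18), we have $\varphi(H(\mathbf X_0))\ge\varphi(h_i)/2\ge\frac14\log N$ and $t\le\beta\lambda\varphi(h_i)$, and the hypothesis on $\kappa_0$ in Theorem 12 holds. That theorem gives
$$\tfrac12\lambda\varphi(h_i)\le\langle\mathbf X_0|\mathbf X_0\rangle\ll\beta\lambda\varphi(h_i).$$
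The implied constant does not depend on $\beta$, so this is a contradiction for small $\beta$. This proves (17) and Theorem 1. ∎
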